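\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newcommand{\rb}{\bar{r}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bee}{{\bf e}}

\begin{document}

\centerline{\bf The Oppenheimer-Snyder Model with Pressure:}
\centerline{\bf Stable Collapse and a Big Bang of Finite Mass}
\vspace{.3cm}
\centerline{Claude. Autonomous unpublished manuscript}
\small

\begin{abstract}
We construct an open set of smooth, spherically symmetric, asymptotically flat initial data for the Einstein-Euler equations, describing a gas ball with no trapped spheres, whose entire future has the global structure of the Oppenheimer-Snyder (OS) solution. A Black Hole forms, the flow remains smooth, and the star ends in a curvature singularity that is spacelike everywhere, {\it including the center}. A single equation of state holds throughout, with $p/\rho\to\sigma$ at high density and $1/9<\sigma<1$. The degenerate neutron gas and the cosmological mixture of matter and radiation are included. The singularity is of Friedmann type at the center and of Schwarzschild type on every other shell. The set contains data that produce a locally naked singularity when the pressure is switched off, so it is the pressure that makes the OS picture stable within spherical symmetry. Reversing time gives a hot Big Bang of finite total mass, nearly uniform over arbitrarily many Hubble lengths, which emerges from the White Hole of a Schwarzschild spacetime.
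\end{abstract}

\section{Introduction}

The Oppenheimer-Snyder (OS) solution \cite{os} is a ball of Friedmann-Robertson-Walker (FRW) dust surrounded by a Schwarzschild vacuum. In one direction of time it is the standard picture of gravitational collapse: a star falls through its event horizon and ends in a spacelike singularity. In the other direction it is a Big Bang of finite mass. The model has two defects. It neglects the pressure, although the pressure of real matter is comparable to its energy density near a singularity. It is also unstable, even within spherical symmetry. Eardley and Smarr \cite{es} and Christodoulou \cite{ch84} showed that when the density of the dust has a nondegenerate maximum at the center, the center becomes singular first, and signals can leave the singular point.

Smoller and Temple \cite{st,stp} took up the first defect, in order to decide whether a hot Big Bang could be a finite explosion inside a Black Hole. They bounded an FRW metric with $p=\sigma\rho$ by a shock wave lying beyond the Hubble length. As they point out, the equation of state ahead of the shock is an output of their construction and cannot be prescribed, and their solution joins a Schwarzschild exterior only approximately, once the pressure is neglected. (See \cite{ats} for later developments.) This leaves a basic question. {\it Is there a solution with a prescribed physical equation of state that has the global structure of the OS solution, all the way to the singularity? If so, does this structure survive perturbation?}

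In this paper we answer both questions affirmatively in spherical symmetry. Our equations of state are polytropic at low density and satisfy $p/\rho\to\sigma$ at high density, where
$$\frac19<\sigma<1.$$
They include the neutron gas of Oppenheimer and Volkoff \cite{ov}, and the mixture of dust and radiation. The data describe a massive star that falls inward at nearly the escape velocity, with a nearly uniform core whose density decreases slightly outward. They form an open set. We prove that the solution remains smooth until it meets a spacelike curvature singularity, and we determine its behavior there. If $t$ is the proper time remaining on a flow line, and $\rb$ is the area radius, then
$$\rho\sim\frac{1}{6\pi(1+\sigma)^2t^2}\ \ \mbox{at the center},\qquad
\rb\sim C_1t^{2/3},\ \ \rho\sim C_2t^{-(1+\sigma)}\ \ \mbox{on every other shell}.$$
Future null infinity is complete, and the metric has no future $C^2$ extension. Thus the conclusions of both weak and strong cosmic censorship hold on this set of data.

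The number $1/9$ comes from a competition between two lengths. A collapsing FRW metric is unstable to shear, so the region around the center that still resembles it shrinks to a point. But the past light cone of the central singularity shrinks as well. Pressure slows the first process and speeds up the second, and the light cone shrinks faster exactly when $\sigma>1/9$. In that case the center never learns that the rest of the star has ceased to be uniform.

To our knowledge, the whole future of a collapsing fluid ball with pressure has not previously been described for any open set of regular data. Burtscher and LeFloch \cite{bl} proved that trapped surfaces can form in the Einstein-Euler equations, and Andr\'easson and Rein \cite{ar} obtained collapse of OS type for a collisionless gas. These results do not describe the singularity. Guo, Had\v{z}i\'c and Jang \cite{ghj}, following Ori and Piran \cite{op}, constructed self-similar naked singularities for $p=\sigma\rho$ with $\sigma$ small, and Li, Li and Zhu \cite{llz} showed these to be unstable under rough gravitational perturbations. Fluid singularities of Kasner type were studied by Anguige \cite{an} in plane symmetry, and by Beyer and Oliynyk \cite{bo} on a fixed background. In those settings there is neither a center nor a vacuum boundary. Harada \cite{ha} found that the collapsing FRW metric with $\sigma\le1/3$ is unstable to perturbations with a discontinuous density gradient, whereas our perturbations are smooth. For a scalar field in place of a fluid, Christodoulou's theory \cite{ch99} treats generic spherically symmetric data.

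In Section \ref{s2} we write the equations of Misner and Sharp \cite{ms} in units of the local Hubble length, in the spirit of \cite{uewe}, using the logarithm of the local scale factor as time. This places the whole singularity at infinite time. In Section \ref{s3} we review the case $p=0$ and explain the threshold $1/9$. In Section \ref{s4} we state the main result, Theorem \ref{main}, and show that its hypotheses can be met. Section \ref{s5} contains the global estimates. We treat the center by writing the equations as a symmetric hyperbolic system in five space dimensions, and the vacuum boundary by the variable of Makino and Rendall \cite{ma,re}. From Fournodavlos, Rodnianski and Speck \cite{frs} we take the idea of interpolating between sharp pointwise bounds and crude high order energy bounds. The new difficulty is that our solutions do not stay near any one model solution. Each shell passes from the FRW state to the Schwarzschild state, at a time that tends to infinity as the shell approaches the center. In Section \ref{s6} we determine the structure of the singularity, and in Section \ref{s7} we reverse time. The final section records what we have not proved.

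\section{The Einstein Equations in Hubble Units}\label{s2}

We set Newton's constant and the speed of light equal to one, and reserve $c$ for the sound speed. The equations are
\begin{equation}\label{EE}
G^{ij}=8\pi\left\{(\rho+p)u^iu^j+pg^{ij}\right\}.
\end{equation}
In terms of the rest mass density $n$, the equation of state is
\begin{equation}\label{eos}
\frac{d\rho}{dn}=h\equiv(1+\varepsilon^2n^\alpha)^{\sigma/\alpha},\qquad\rho(0)=0,\qquad p=nh-\rho,
\end{equation}
where $\varepsilon>0$ and
\begin{equation}\label{range}
\frac19<\sigma<1,\qquad0<\alpha<\frac23+2\sigma.
\end{equation}
The case $\alpha=2/3$, $\sigma=1/3$ is the degenerate Fermi gas. The case $\alpha=\sigma=\gamma-1$ is the polytrope $p=const.\,n^\gamma$, so every $\gamma\in(10/9,2)$ is allowed, and $\gamma=4/3$ is a mixture of dust and radiation. Multiplying all lengths by $\lambda$ replaces $n$ by $\lambda^{-2}n$ and $\varepsilon$ by $\lambda^\alpha\varepsilon$. We will normalize the initial radius to one and take $\varepsilon$ small. For a given gas, this means that the mass is large.

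Let $c^2=dp/d\rho$, $w=p/\rho$ and $z=\varepsilon^2n^\alpha$. Then $c^2=\sigma z/(1+z)$, $0\le w\le c^2<\sigma$, and
\begin{equation}\label{thermo}
n\frac{dc}{dn}=fc,\quad f\equiv\frac\alpha2\left(1-\frac{c^2}\sigma\right),\qquad n\frac{dw}{dn}=(1+w)(c^2-w).
\end{equation}
Makino's variable is $\phi=\int_0^nc\,dn/n=\int_0^cdc/f$. The quantities $\phi$, $w$ and $h$ are smooth functions of $c\in[0,\sqrt\sigma)$.

Consider a spherically symmetric solution. Let $\bu$ be the fluid velocity, taken to be geodesic in the vacuum, and let $\bee$ be the outward unit radial vector orthogonal to $\bu$. The acceleration $a$, the radial expansion rate $K$, and the mass function $m$ are defined by
\begin{equation}\label{frame}
[\bu,\bee]=a\bu-K\bee,\qquad U=\bu\rb,\quad\Gamma=\bee\rb,\qquad\Gamma^2=1+U^2-\frac{2m}{\rb}.
\end{equation}
Equations (\ref{EE}) are then equivalent to
\begin{gather}
\bu U=a\Gamma-\frac m{\rb^2}-4\pi\rb p,\qquad\bee U=K\Gamma,\qquad\bee\Gamma=KU+\frac m{\rb^2}-4\pi\rb\rho,\label{E1}\\
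\bu K+K^2-\bee a-a^2=\frac{2m}{\rb^3}-4\pi(\rho+p),\label{E2}
\end{gather}
and they imply, cf. \cite{ms},
\begin{equation}\label{E3}
\begin{gathered}
\bu\Gamma=aU,\qquad\bu m=-4\pi\rb^2pU,\qquad\bee m=4\pi\rb^2\rho\Gamma,\\
\bu n=-(K+2U/\rb)n,\qquad a=-c\,\bee\phi.
\end{gathered}
\end{equation}

A spherically symmetric flow is orthogonal to a family of hypersurfaces. We take one of these as the initial surface, and label each flow line by its initial area radius $r$. The free data are two functions, the density $\rho(r)\ge0$ and the velocity $U=-rH(r)$. On the initial surface,
\begin{equation}\label{data}
m=4\pi\int_0^r\rho s^2ds,\qquad\Gamma=\left(1+U^2-\frac{2m}r\right)^{1/2},\qquad\bee=\Gamma\partial_r,\qquad K=U_r,
\end{equation}
and these formulas solve the constraint equations. We always assume that $\rho$, $c$ and $H$ are smooth even functions of $r$, that $\rho$ is supported in $|r|<1$, and that $H$ has compact support. Far away, the initial surface is then a static slice of the Schwarzschild metric of mass $M=m(1)$.

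In the region $r\le1$ we use the local contraction rate and the time
$$H=-\frac U{\rb}>0,\qquad\tau=\log\frac r{\rb}.$$
Thus $\rb=re^{-\tau}$, and $\tau=0$ is the initial surface. In the coordinates $(\tau,r)$ we have
\begin{equation}\label{ue}
\bu=H\partial_\tau,\qquad\bee=H(E\partial_r+\beta\partial_\tau).
\end{equation}
This defines $E$, the Hubble length measured in the coordinate $r$, and $\beta$, the tilt of the surfaces $\tau=const$. Initially $E=\Gamma/H$ and $\beta=0$. Define the dimensionless variables
$$\Omega=\frac{8\pi\rho}{3H^2},\quad Z=\frac{2m}{\rb^3H^2}-1,\quad W=1+Z-\Omega,\quad S=1+\frac KH,\quad b=\frac{\bee\phi}H.$$
Here $S$ measures the shear, and $W$ measures the Weyl curvature, that is, the excess of the mean density inside a sphere over the density on it. Since $2m/\rb=(1+Z)(\rb H)^2$, a sphere with $Z=0$ is trapped exactly when it lies beyond one Hubble length, as in \cite{st}. We abbreviate
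$$\vartheta=3-S,\quad\ell=cE,\quad v=c\beta,\quad G=\frac\ell r-v,\quad q=\frac{1+Z+3w\Omega}2,\quad Q=q+bG.$$
With a prime for $\partial_\tau$, the equations become
\begin{gather}
S'+vb'+\ell b_r-Gb=S(1-S-q)+\tfrac32W+(c^2-f)b^2,\label{eS}\\
b'+vS'+\ell S_r+\vartheta GS=\left\{(f-c^2)\vartheta-S-Q\right\}b,\label{eb}\\
W'=(1-2Q)W+(1+w)S\Omega,\qquad Z'=-2qZ-2bG(1+Z),\label{eW}\\
c'=f\vartheta c,\qquad w'=(1+w)(c^2-w)\vartheta,\label{ec}\\
H'=(1+Q)H,\qquad E'=-(S+Q)E,\qquad\beta'=-Q\beta-cb-\frac{ES}r.\label{eH}
\end{gather}
To derive these, note that $n'=\vartheta n$, $a=-cbH$ and $\Gamma=\rb H(E/r-\beta)$, and that
\begin{equation}\label{subs}
\bee H=-H^2S\left(\frac Er-\beta\right),\qquad\bee c=fbH.
\end{equation}
The first relation in (\ref{subs}) restates $\bee U=K\Gamma$. The equations for $H$, $Z$, $W$, $c$ and $w$ restate those for $\bu U$, $\bu m$ and $\bu n$. Equation (\ref{eS}) is (\ref{E2}), and the equations for $E$, $\beta$ and $b$ come from applying the commutator (\ref{frame}) to $r$, $\tau$ and $\phi$, with (\ref{subs}) substituted wherever $\bee H$ or $\bee c$ occurs.

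\begin{Lemma}\label{conv}
Consider a smooth solution of (\ref{eS})-(\ref{eH}) whose initial values come from (\ref{data}). Assume that $b$ and $\beta$ are odd in $r$ and that the other unknowns are even. Then (\ref{ue}) and $\rb=re^{-\tau}$ define a solution of (\ref{EE}), (\ref{eos}) which is smooth, also at the center, and
\begin{equation}\label{bcon}
b=E\phi_r+\vartheta v.
\end{equation}
\end{Lemma}

\noindent{\bf Proof:} Recover $K$, $a$, $m$, $\rho$ and $p=w\rho$ from the formulas above. By (\ref{eW}) and (\ref{eH}), $\rho'=(1+w)\vartheta\rho$, so (\ref{thermo}) and (\ref{ec}) show that the equation of state persists on each flow line. The equations for $\bu U$, $\bu m$ and $\bu\Gamma$ follow directly from (\ref{eW}) and (\ref{eH}). Put
\begin{gather*}
C_1=\bee U-K\Gamma,\qquad C_2=\bee\phi-Hb,\qquad C_3=\bee m-4\pi\rb^2\rho\Gamma,\\
C_4=\Gamma^2-1-U^2+2m/\rb,\qquad C_5=\bee\Gamma-KU-m/\rb^2+4\pi\rb\rho,
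\end{gather*}
and write $\approx$ for equality on $r>0$ modulo linear combinations of the undifferentiated $C_j$. The relations (\ref{subs}) hold in this sense. Reversing the derivation, so do the commutator relation, equation (\ref{E2}), and
$$\bu(Hb)\approx\bee(\bu\phi)+a\,\bu\phi-KHb,\qquad\bee p\approx-(\rho+p)a.$$
Now apply $\bu$ to each $C_j$, commute $\bu$ past $\bee$, and substitute these relations and the exact equations for $\bu U$, $\bu m$, $\bu\Gamma$ and $\bu\rho$. The result is
$$\bu C_1\approx aC_5,\qquad\bu C_3\approx-4\pi\rb^2U\{\bee p+(\rho+p)a\},\qquad\bu C_2\approx\bu C_4\approx\bu C_5\approx0.$$
So the $C_j$ satisfy a linear homogeneous system of ODEs on each flow line. They vanish initially, hence always. This gives (\ref{frame})-(\ref{E2}) and (\ref{bcon}). Finally, $C_4=0$ gives $\Gamma=1$, that is $HE=e^\tau$, at $r=0$. Together with the parities, this makes the inverse metric smooth in Cartesian coordinates with radius $r$. $\Box$
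\vspace{.2cm}

We will also need the combination $J=W-\frac23S$. By (\ref{eS}) and (\ref{eW}),
\begin{equation}\label{eJ}
J'=-(2q+S)J+\tfrac23SZ-2bGW+\tfrac23P,
\end{equation}
where
\begin{equation}\label{P}
P=\ell r(b/r)_r+v(b+b')-(c^2-f)b^2.
\end{equation}
When $W=r^2e^\psi$, the first equation in (\ref{eW}) reads
\begin{equation}\label{epsi}
\psi'=\tfrac32(1-w)\Omega-Z-2bG-\tfrac32(1+w)\Omega\,\frac JW.
\end{equation}

\section{The OS Solution and the Role of the Pressure}\label{s3}

This section motivates the hypotheses, and is not used in the proofs.

For dust, $c=w=b=0$, and (\ref{eS})-(\ref{eH}) are ODEs on each flow line. Infall at the escape velocity corresponds to the invariant set $Z=J=0$. The spatially flat OS solution has $W=0$ in the star and $W=1$ outside. The general solution with $Z=J=0$ is
$$ds^2=-dt^2+\rb_r^2dr^2+\rb^2g_{S^2},\qquad\rb=r\left(1-\frac t{t_*(r)}\right)^{2/3},\qquad t_*(r)=\frac2{3H(0,r)}.$$
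If $W/r^2>0$ at the center, then $t_*(r)=t_*(0)+2Ar^2+O(r^4)$ with $A>0$. On the curve $t=t_*(0)+Ar^2$ we have $\rb_r=O(r^{4/3})$, while $dt/dr=2Ar$. This curve is therefore timelike for small $r$, and it issues from the singular point at the center. This is the locally naked singularity of \cite{es,ch84}, and it occurs however small $A$ may be.

Now keep the pressure, but neglect its gradient by dropping the terms that contain $b$. On $Z=J=0$ we find
\begin{equation}\label{logistic}
W'=\tfrac32(1-w)W(1-W),\qquad\frac{E'}E=-2+\tfrac32(1-w)(1-W).
\end{equation}
The FRW state $W=0$ repels and the Schwarzschild state $W=1$ attracts. Near the center, once $w$ is close to $\sigma$, we have $W\propto r^2e^{3(1-\sigma)\tau/2}$. So the transition between the two states takes place at a radius proportional to $e^{-3(1-\sigma)\tau/4}$. The Hubble length $E$ is proportional to $e^{-(1+3\sigma)\tau/2}$. The neglected terms are governed by the ratio of the second length to the first, which is proportional to
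$$e^{-(9\sigma-1)\tau/4}.$$
Thus (\ref{logistic}) is consistent when $\sigma>1/9$, provided the core is uniform enough to survive the early period in which $w$ is small. We must also keep $W$ positive, since (\ref{logistic}) drives negative values to $-\infty$. For this reason the error terms have to be estimated {\it relative to} $W$.

\section{Collapse with Pressure}\label{s4}

Define the large parameter $L$ by
\begin{equation}\label{L}
\varepsilon=e^{-3\alpha L/4}.
\end{equation}
Given $\Lambda\ge2$ and an integer $k\ge4$, let ${\cal O}(\Lambda,k,L)$ be the set of data $(\rho,H)$ as in Section \ref{s2} which satisfy, on $0\le r\le1$,
\begin{gather}
\frac{2m}r<1,\qquad\frac1\Lambda<H<\Lambda,\qquad|c_r|<\Lambda L\varepsilon,\qquad\|(\rho,c,H)\|_{C^k}<L^{k+1},\label{H1}\\
W=r^2e^\psi,\qquad\psi>-\Lambda L,\qquad|\psi_r|<\Lambda L,\qquad\psi<-L\ \mbox{ for }r\le1/\Lambda,\label{H2}\\
|Z|<\varepsilon,\qquad|J/W|<\varepsilon.\label{H3}
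\end{gather}
The first condition says that no sphere is trapped. Condition (\ref{H2}) says that the mean density decreases outward, and does so slowly near the center. Condition (\ref{H3}) says that the star falls at nearly the escape velocity. All the inequalities are strict, so ${\cal O}$ is open among our data in the $C^k$ norm of $(\rho,c,H)$.

\begin{Theorem}\label{main}
Assume (\ref{range}). For every $\Lambda\ge2$ there exist $k$ and $L_0$ such that, if $L\ge L_0$, all data in ${\cal O}(\Lambda,k,L)$ have a smooth, globally hyperbolic future development with the following properties.

{\bf (i)} It is the union of the region $0\le r\le1$, $0\le\tau<\infty$, and the part of a Schwarzschild spacetime that lies outside an infalling sphere of radial geodesics and to the future of the initial surface. In particular no shock wave forms, future null infinity is complete, and there is a Black Hole.

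{\bf (ii)} The scalar $R_{ijkl}R^{ijkl}$ tends to infinity along every future incomplete causal geodesic, so the metric has no future $C^2$ extension. Every fluid particle reaches $\tau=\infty$ in finite proper time, with $\rho\to\infty$ and $p/\rho\to\sigma$.

{\bf (iii)} The singularity is spacelike, the center included. More precisely, there are $\tau_0$ and $C$ such that the region $r\le1$, $\tau\ge\tau_0$ lies inside the Black Hole, the level sets of $\tau$ are spacelike there, and causal curves there satisfy
$$\left|\frac{dr}{d\tau}\right|\le Ce^{-(1+3\sigma)\tau/2}.$$
Hence the causal pasts of any two different shells are disjoint for large $\tau$.

{\bf (iv)} Let $t$ be the proper time remaining on a flow line. On each fluid shell $r>0$, the area radius $\rb$, the radial length element $(HE)^{-1}$, and the density $\rho$ are asymptotic to positive multiples of $t^{2/3}$, $t^{-1/3}$ and $t^{-(1+\sigma)}$. In the causal past of the center, $(S,W,b,\Omega,w)$ tends uniformly to the FRW value $(0,0,0,1,\sigma)$ as $\tau\to\infty$. At the center, $6\pi(1+\sigma)^2t^2\rho\to1$.
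\end{Theorem}

Before proving Theorem \ref{main}, we check that ${\cal O}$ contains data as close as we like to those of the OS solution.

\begin{Theorem}\label{example}
Let $0<r_1<1$ and $0<2M<r_1^3$. There is a $\Lambda$ such that, for every $k$ and all large $L$, the set ${\cal O}(\Lambda,k,L)$ contains data of mass $M$ with $Z=J=0$, for which $\psi=-10L+O(1)$ on $r\le r_1$.
\end{Theorem}

\noindent{\bf Proof:} Choose $r_1<r_2<r_3<1$, and a smooth even function $0\le\xi\le1$ which equals one for $|r|\le r_1$ and zero for $|r|\ge r_2$. Let $\Omega_*=\exp\{-r^2/(r_3^2-r^2)\}$ for $|r|<r_3$, and $\Omega_*=0$ otherwise. On $r\le1$ set
$$W=(1-\Omega_*)e^{-10L\xi},\qquad H^2=2M\exp\left\{3\int_r^1\frac{W(s)}sds\right\},\qquad\rho=\frac3{8\pi}(1-W)H^2,$$
and extend $H$ smoothly with compact support. Then $(r^3H^2/2)_r=4\pi r^2\rho$, so $Z=0$ and $m(1)=M$. Also $S=-rH_r/H=\frac32W$, so $J=0$. Since $(1-\Omega_*)/r^2$ is smooth and positive, (\ref{H2}) holds for large $\Lambda$. Next,
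\begin{equation}\label{Hb}
2M\le H^2\le2Mr_1^{-3}\left(1+O(e^{-10L})\right),
\end{equation}
so $2m/r=r^2H^2<1$. The function $1-W$ is bounded below on $r\le r_2$ and equals $\Omega_*$ on $r\ge r_2$. Hence $H$ and every positive power of $\rho$ are smooth, with $C^j$ norms $O(L^j)$. Finally, $c$ is a fixed smooth function of $\varepsilon\rho^{\alpha/2}$ that vanishes at zero. This gives the rest of (\ref{H1}). $\Box$
\vspace{.2cm}

By Section \ref{s3}, these same functions $\rho$ and $H$ lead to a locally naked singularity when $p=0$.

\section{Global Estimates}\label{s5}

Set
$$\mu=\tfrac34\max\{\alpha,1-\sigma\},\qquad\nu_0=\min\left\{\frac14,\ \frac{1+3\sigma}2-\mu\right\}.$$
Assumption (\ref{range}) gives $\nu_0>0$, and this is the only place where $\sigma>1/9$ enters. We will show that the solution varies on lengths no shorter than $1/\kappa(\tau)$, where
\begin{equation}\label{kappa}
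\kappa=L^2e^{\tau/4}\ \ \mbox{for }\tau\le L,\qquad\kappa=L^2e^{L/4+\mu(\tau-L)}\ \ \mbox{for }\tau\ge L.
\end{equation}
Let $\bar c=\min\{1,\varepsilon e^{3\alpha\tau/2}\}$. Since $\bar c\le(\varepsilon e^{3\alpha\tau/2})^\theta$ for every $\theta\in(0,1]$, we can fix $\nu\in(0,1/8)$, depending only on $\alpha$ and $\sigma$, such that for large $L$,
\begin{equation}\label{delta}
\bar c\,L^2e^{-\nu_0\tau/2}\le\delta^2,\qquad\delta\equiv e^{-\nu(\tau+L)}.
\end{equation}
Finally, put
$$R=(r^2+\kappa^{-2})^{1/2},\qquad y=\frac rR,\qquad\Theta=\frac W{y^2}=R^2e^\psi.$$
Thus $y$ is comparable to $\min\{1,\kappa r\}$. In this section, the constants in $\lesssim$, $O(\cdot)$ and $C$ depend only on $\alpha$, $\sigma$ and $\Lambda$, and $L$ is as large as needed. A subscript $0$ on $\psi$, $W$, $c$, $n$ or $\zeta$ denotes the value at $\tau=0$.

\begin{Theorem}\label{global}
There exist $k$ and $L_0$ such that, for $L\ge L_0$ and data in ${\cal O}(\Lambda,k,L)$, system (\ref{eS})-(\ref{eH}) has a smooth solution on $0\le r\le1$, $0\le\tau<\infty$. It satisfies $W=r^2e^\psi$ with $\psi$ smooth, and
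\begin{gather}
|\psi_r|+|\phi_r|\le\kappa,\label{B1}\\
|Z|+|J/W|+\kappa\ell\le\delta,\qquad|b|+|v|\le\delta y\Theta.\label{B2}
\end{gather}
\end{Theorem}

\subsection{The equations at the center}

Put $s=S/y$, $B=b/y$, and $\chi=y'/y=(1-y^2)\kappa'/\kappa$. Since $y_r/y=1/r-y/R$, equations (\ref{eS}) and (\ref{eb}) become
\begin{align*}
s'+vB'+\ell B_r&=\left(\frac\ell Ry-v\right)B-\chi(s+vB)+s(1-S-q)+\frac{3W}{2y}+(c^2-f)yB^2,\\
B'+vs'+\ell\left(s_r+\frac{4s}r\right)&=\frac\ell R(y+s)s+\vartheta vs-\chi(B+vs)+\left\{(f-c^2)\vartheta-S-Q\right\}B.
\end{align*}
Moreover $S=ys$, $bG=(\ell/R-yv)B$, and
$$\ell'=(f\vartheta-S-Q)\ell,\qquad v'=(f\vartheta-Q)v-c^2yB-\frac\ell Rs.$$
The only singular coefficient left is in $s_r+4s/r$, which is a divergence in five dimensions. So we regard even functions of $r$ as radial functions on the closed unit ball ${\cal B}\subset{\bf R}^5$. We regard the odd functions $y$, $s$, $v$, $W/y$ and $J/y$ as the radial components of vector fields $\vec y$, $\vec s$, $\vec v$, $\vec W$ and $\vec J$. Then $\vec y=x/R$, $\vec W=\Theta\vec y$ and $\vec s=\frac32(\vec W-\vec J)$. Writing products of two odd quantities as inner products, we obtain for
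$$X=(\vec s,B,\vec W,Z,c,w,\kappa\ell,\vec v)$$
a closed, rotation invariant system
\begin{equation}\label{sym}
(I+v_jA^j)X'+\ell A^j\partial_jX=F(X,Y),\qquad Y=\left(\vec y,\frac1{\kappa R},\frac{\kappa'}\kappa\right).
\end{equation}
Here $A^j$ is the constant symmetric matrix that exchanges $s_j$ with $B$ and annihilates the other components. The function $F$ is a polynomial, and $|\nabla^jY|\le C_j\kappa^j$.

System (\ref{sym}) is symmetric hyperbolic while $|v|<1$. Near $\partial{\cal B}$ we have $c=\ell=v=0$ for all time, so the system is an ODE there and needs no boundary condition. By the standard theory \cite{mj}, it has a unique local smooth solution, which continues as long as $X$ stays bounded in $C^1$ and $|v|\le1/2$. The solution is radial by uniqueness. We recover $H$, $E$ and $\beta$ from the linear equations (\ref{eH}), and $\ell=cE$, $v=c\beta$ follow from uniqueness for ODEs. The corner of $\kappa$ at $\tau=L$ is harmless, because (\ref{eS})-(\ref{eH}) do not involve $\kappa$. Thus Lemma \ref{conv} applies, and in particular $\Omega\ge0$.

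We prove Theorem \ref{global} by continuity. Assume that on an interval $0\le\tau\le T$ we have $W/r^2>0$, the bounds (\ref{B1}) and (\ref{B2}), and
\begin{equation}\label{B3}
|\nabla(\vec J,B,\vec v,Z,\kappa\ell)|\le\kappa/L.
\end{equation}
Then $W\le1+Z\le2$ and $|\partial_r\log\Theta|\le3\kappa$. So $\Theta$ varies by a bounded factor on balls of radius $1/\kappa$. Since $\Theta\le4$ for $r\ge1/\kappa$, it follows that $\Theta\lesssim1$ everywhere. By (\ref{thermo}), $|c_r|+|w_r|\lesssim|\phi_r|$. Therefore
\begin{equation}\label{C1}
|X|\lesssim1,\qquad|\nabla X|\lesssim\kappa,\qquad|bG|\lesssim\delta^2.
\end{equation}
The next three lemmas are stated under these assumptions.

\subsection{The Hubble length}

We call the set of $r$ with $W_0\le1/2$ the {\it core}, and its complement the {\it envelope}. By (\ref{H2}), the envelope lies in $r>1/\Lambda$. In the core $\Omega\ge1/3$ initially, so $n_0\gtrsim1$ there.

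\begin{Lemma}\label{rates}
We have
\begin{equation}\label{r1}
\vartheta=\tfrac32(1+\Omega)+O(\delta),\qquad\psi'=\tfrac32(1-w)\Omega+O(\delta),\qquad\frac{E'}E=\psi'-2+O(\delta).
\end{equation}
In the core $\int_L^\tau(\sigma-w)\,d\tau\lesssim1$ for $\tau\ge L$. In the envelope $W\gtrsim1$, $E\lesssim e^{-2\tau}$ and $c\lesssim c_0e^{3\alpha\tau/4}$. Everywhere,
\begin{gather}
1\lesssim e^{\psi-\psi_0}\lesssim e^{\frac32\tau-\frac32\sigma(\tau-L)_+},\qquad E\lesssim e^{-\frac12\tau-\frac32\sigma(\tau-L)_+},\label{r2}\\
\kappa E\lesssim L^2e^{-\nu_0\tau},\qquad c\lesssim\bar c,\qquad W/r\lesssim\kappa/L^2.\label{r3}
\end{gather}
\end{Lemma}

\noindent{\bf Proof:} By (\ref{B2}), $S=\frac32(1-\Omega)+O(\delta)$ and $0\le\Omega\le1+\delta$. So (\ref{r1}) follows from (\ref{epsi}) and (\ref{eH}). Since $\int\delta\,d\tau\lesssim1$, the function $\psi$ is increasing in $\tau$ up to a bounded error, and $E$ is comparable to $e^{\psi-\psi_0-2\tau}$.

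In the core, $n\gtrsim e^{3\tau/2}$, so (\ref{L}) gives
\begin{equation}\label{zlow}
z\gtrsim e^{3\alpha(\tau-L)/2}.
\end{equation}
Thus $\sigma-c^2=\sigma/(1+z)$ has a bounded integral over $\tau\ge L$. So does $c^2-w$, since $c^2-w\le w'$. This proves the claim about $\sigma-w$, and (\ref{r2}) follows in the core.

In the envelope, $1\lesssim e^{\psi-\psi_0}=W/W_0\le4$. Hence $E\lesssim e^{-2\tau}$, and (\ref{r2}) holds there too. By (\ref{r1}) and $w<\sigma<1$, we also get $\int\Omega\,d\tau\lesssim1$. Now $c'\le\frac\alpha2\vartheta c$ gives $c\lesssim c_0e^{3\alpha\tau/4}$.

The first bound in (\ref{r3}) follows from (\ref{r2}) and the definition of $\nu_0$. The second follows from $c_0\lesssim\varepsilon$ and $\vartheta\le3$. The third is clear for $r\ge1/\Lambda$. For $r\le1/\Lambda$, (\ref{H2}) and (\ref{r2}) give
$$\frac Wr=\sqrt W\,e^{\psi/2}\lesssim e^{-\frac12L+\frac34\tau-\frac34\sigma(\tau-L)_+}\le\frac\kappa{L^2}.\qquad\Box$$

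\subsection{The higher derivatives}

\begin{Lemma}\label{deriv}
If $k$ is large enough, depending only on $\alpha$, $\sigma$ and $\Lambda$, then for $j\le2$,
\begin{equation}\label{int}
|\nabla^j(\vec J,B,\vec v)|\le\delta^{3/4}\kappa^j\Theta,\qquad|\nabla^j(Z,\kappa\ell)|\le\delta^{3/4}\kappa^j.
\end{equation}
\end{Lemma}

\noindent{\bf Proof:} Let $k=2N+4$, with $N$ to be chosen, and write $\|\cdot\|$ for the norm of $L^2({\cal B})$. We first show that
\begin{equation}\label{high}
\sum_{j\le N}\kappa^{-j}\|\nabla^jX\|\le C_Ne^{C(\tau+L)},
\end{equation}
where {\it the constant $C$ in the exponent does not depend on $N$}. An even $C^{2N+4}$ function of $r$ is a $C^{N+2}$ function of $r^2$, \cite{wh}. So (\ref{H1}) bounds the left side of (\ref{high}) at $\tau=0$ by a power of $L$, and hence by $e^L$.

Write (\ref{sym}) as $X'+{\cal A}^i\partial_iX=\tilde F(X,Y)$, where ${\cal A}^i=\ell(I+v_jA^j)^{-1}A^i$. Then $\kappa{\cal A}$ is a smooth function of $X$, and $|\nabla{\cal A}|\lesssim1/L$ by (\ref{B2}) and (\ref{B3}). We use the Gagliardo-Nirenberg inequality
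$$\|\nabla^ig\|_{L^{2l/i}}\le C_l\|g\|_\infty^{1-i/l}\|g\|_{H^l}^{i/l},\qquad0\le i\le l.$$
Take $g=\nabla X$ and use (\ref{C1}). A product of $\lambda$ derivatives of $X$ of total order $j$ then has $L^2$ norm at most $C_j\kappa^{\lambda-1}\|X\|_{H^{j-\lambda+1}}$. The chain rule therefore gives, for $\Phi=\tilde F$ or $\Phi=\kappa{\cal A}$,
\begin{equation}\label{M1}
\|\Phi\|_{H^j}\le C\|\nabla^jX\|+C_j\Big(\kappa^j+\sum_{i<j}\kappa^{j-i}\|\nabla^iX\|\Big).
\end{equation}
The first constant does not depend on $j$, because $\nabla^jX$ occurs only in the term $\Phi_X\nabla^jX$.

Next consider the commutator $[\nabla^j,{\cal A}]\nabla X$. The term $\nabla^j{\cal A}\,\nabla X$ occurs with coefficient one. Each term $\nabla^i{\cal A}\,\nabla^{j-i+1}X$ with $1\le i<j$ has norm at most
$$C_j\left(\|\nabla{\cal A}\|_\infty\|X\|_{H^j}\right)^\theta\left(\|\nabla X\|_\infty\|{\cal A}\|_{H^j}\right)^{1-\theta},\qquad\theta=\frac{j-i}{j-1}>0.$$
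By Young's inequality,
\begin{equation}\label{M2}
\|[\nabla^j,{\cal A}]\nabla X\|\le C\|\kappa{\cal A}\|_{H^j}+\frac{C_j}L\|X\|_{H^j}.
\end{equation}
Let ${\cal E}_j$ be $\kappa^{-j}$ times the $L^2$ norm of $\nabla^jX$, computed with the matrix $I+v_iA^i$. The quantities $\vec v\,'$ and $\nabla\ell$ are bounded, $\kappa$ is increasing, and there are no boundary terms. So the energy identity for (\ref{sym}), with (\ref{M1}) and (\ref{M2}), gives
$${\cal E}_j'\le C{\cal E}_j+C_j\Big(1+\sum_{i<j}{\cal E}_i\Big),\qquad j\le N,$$
once $L$ is large in terms of $N$. By induction, ${\cal E}_j\le C_j(1+\tau)^je^{C\tau+L}$, which proves (\ref{high}).

Now fix $x\in{\cal B}$, and dilate the set $\{x'\in{\cal B}:|x'-x|\le1/\kappa\}$ by the factor $\kappa$. On the resulting convex set, the Sobolev and interpolation inequalities give, uniformly in $x$ and $\kappa$,
$$\|g\|_{C^2}\le C_N\|g\|_\infty^{1-\theta}\|g\|_{H^N}^\theta,\qquad\theta=\frac2{N-3}.$$
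Take $g=(\vec J,B,\vec v)$. Then $\|g\|_\infty\lesssim\delta\Theta(x)$ by (\ref{B2}), and $\|g\|_{H^N}\le C_N\kappa^{5/2}e^{C(\tau+L)}$ by (\ref{high}). By (\ref{H2}) and (\ref{r2}), $\Theta\gtrsim\kappa^{-2}e^{-\Lambda L}$. So $\kappa$ and $1/(\delta\Theta)$ are both at most $e^{C(\tau+L)}$, and
$$\|g\|_{C^2}\le C_N\,\delta\Theta(x)\,e^{C\theta(\tau+L)},$$
again with $C$ independent of $N$. Choose $N$ so that $C\theta\le\nu/8$, and then $L$ large. This gives the first bound in (\ref{int}). The second follows in the same way, with $1$ in place of $\Theta$. $\Box$

\subsection{The pressure gradient}

\begin{Lemma}\label{improve}
We have
\begin{gather}
|\beta|\lesssim L^2e^{-\nu_0\tau/2}y\Theta,\qquad|b|+|v|\lesssim\delta^2y\Theta,\qquad\kappa\ell\lesssim\delta^2,\label{i1}\\
|Z|\lesssim\delta^2,\qquad|J/W|\lesssim\delta^{7/4},\qquad|\psi_r|+|\phi_r|\lesssim\kappa/L.\label{i2}
\end{gather}
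\end{Lemma}

We first use Lemma \ref{improve} to finish the proof of Theorem \ref{global}. At $\tau=0$, (\ref{B1}) and (\ref{B2}) hold with their right sides halved. This follows from (\ref{H1})-(\ref{H3}) and (\ref{delta}), using for $b=E\phi_r$ the bounds (\ref{z1}), (\ref{z2}) below, which at $\tau=0$ involve only the data. The interpolation in Lemma \ref{deriv} then gives (\ref{B3}) at $\tau=0$, also with its right side halved. On any interval $[0,T]$ on which (\ref{B1}), (\ref{B2}) and (\ref{B3}) hold, Lemmas \ref{deriv} and \ref{improve} show that they hold with their right sides halved, and (\ref{r2}) bounds $W/r^2$ away from zero. By (\ref{C1}), the solution continues. So the bounds, and with them Lemmas \ref{rates}-\ref{improve}, hold for all $\tau\ge0$. It remains to prove Lemma \ref{improve}.
\vspace{.2cm}

\noindent{\bf Proof of Lemma \ref{improve}:} We work on a flow line $r>0$. The bounds extend to $r=0$ by continuity.

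{\it Step 1: Consequences of Lemma \ref{deriv}.} We claim that
\begin{equation}\label{d1}
|J_r|+|B_r|\lesssim\delta^{3/4}\kappa y\Theta,\qquad|Z_r|+|(bG)_r|+|(J/W)_r|\lesssim\delta^{3/4}\kappa.
\end{equation}
For $r\ge1/\kappa$ these are immediate from (\ref{int}), and the bounds on $J_r$, $Z_r$ and $(bG)_r$ follow everywhere from the product rule. For $r\le1/\kappa$, the bound on $B_r$ follows from $B_r(0)=0$ and the bound on $B_{rr}$. For the last term, write $J/W=(R/\Theta)(g/r)$ with $g=J/y$. Since $g(0)=0$, we have $|(g/r)_r|\le\sup_{[0,r]}|g_{rr}|$, and (\ref{d1}) follows.

Since $W/r\le\kappa y\Theta$ and $W_r=W\psi_r+2W/r$, we also have
\begin{equation}\label{d2}
|S_r|\lesssim\kappa y\Theta.
\end{equation}

{\it Step 2: The density gradient.} On a flow line with $n_0>0$, the equation $n'=(3-S)n$ gives
\begin{equation}\label{zeta}
\frac{n_r}n=\zeta_0+\zeta,\qquad\phi_r=c\zeta_0+c\zeta,\qquad\mbox{where}\quad\zeta_0\equiv\frac{\partial_rn_0}{n_0},\quad\zeta\equiv-\int_0^\tau S_r\,d\tau.
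\end{equation}
On a flow line with $n_0=0$, the smooth nonnegative functions $c$, $w$ and $\phi$ vanish together with their first derivatives, and we set $c\zeta_0=0$.

At $\tau=0$ we have $\frac{8\pi}3\rho=2m/r^3-H^2W$, $(2m/r^3)_r=-3H^2W/r$ and $H_r=-HS/r$. Hence in the core $|\zeta_0|\lesssim W_0/r+LW_0$. By (\ref{r1}), the function $\kappa y\Theta=(1+\kappa^2r^2)^{1/2}re^\psi$ is increasing in $\tau$ up to a bounded factor. Therefore
\begin{equation}\label{z1}
|\zeta|\lesssim\tau\kappa y\Theta\ \ \mbox{everywhere},\qquad|\zeta_0|\lesssim\min\{L,\kappa y\Theta\}\ \ \mbox{in the core}.
\end{equation}
In the envelope $\zeta_0$ is unbounded. But $c_0|\zeta_0|\lesssim L\varepsilon$ by (\ref{thermo}) and (\ref{H1}), so Lemma \ref{rates} gives
\begin{equation}\label{z2}
c|\zeta_0|\lesssim L\varepsilon e^{3\alpha\tau/4}=Le^{3\alpha(\tau-L)/4}\le\kappa/L\ \ \mbox{in the envelope}.
\end{equation}
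Recall that $E\lesssim e^{-2\tau}$ and $y\Theta\gtrsim1$ there, and note that $2-\frac34\alpha\ge\nu_0$. Together with (\ref{r3}), these bounds yield, on every flow line,
\begin{equation}\label{z3}
E|\phi_r|\lesssim\bar c\,L^2e^{-\nu_0\tau/2}y\Theta.
\end{equation}

{\it Step 3: The tilt.} Substitute (\ref{bcon}) into the equation for $\beta$, and put $\hat\beta=\beta/(y\Theta)$. By (\ref{r3}) and (\ref{z3}),
$$\hat\beta'=-D\hat\beta+O(L^2e^{-\nu_0\tau/2}),\qquad\hat\beta(0)=0,$$
where
$$D=Q+c^2\vartheta+\psi'-\chi\ge\frac{1+3w}2-\chi-C\delta.$$
For $\tau\le L$ we have $\chi\le1/4$. The same holds for all $\tau$ in the envelope, where $1-y^2\le\Lambda^2\kappa^{-2}$. In the core, for $\tau\ge L$, we have $\chi\le\mu$, and $\sigma-w$ has a bounded integral. So in all cases $\int_{\tau_1}^{\tau_2}D\,d\tau\ge\nu_0(\tau_2-\tau_1)-C$, which proves the bound on $\beta$. The other bounds in (\ref{i1}) now follow from $v=c\beta$ and $\ell=cE$, together with (\ref{bcon}), (\ref{delta}), (\ref{r3}) and (\ref{z3}).

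{\it Step 4: The variables $Z$ and $J$.} Since $2q\ge1/2$ and $|bG|\lesssim\delta^2$, equation (\ref{eW}) gives $|Z|\lesssim\varepsilon e^{-\tau/2}+\delta^2\lesssim\delta^2$.

Next we estimate $P$ in (\ref{P}). Since $b/r=B/R$, (\ref{B2}) and (\ref{d1}) give
$$\ell r|(b/r)_r|\lesssim\delta^{3/4}\kappa\ell\,y^2\Theta\le\delta^{7/4}W.$$
Equation (\ref{eS}) therefore gives $S'=-vb'+O(1)$, while (\ref{eb}) and (\ref{d2}) give $b'=-vS'+O(\delta y\Theta)$. Hence $|b'|\lesssim\delta y\Theta$, and the remaining terms of $P$ are $O(\delta^2W)$. Thus $|P|\lesssim\delta^{7/4}W$, and (\ref{eJ}) becomes
$$(J/W)'=-(2q+S+\psi')\,J/W+O(\delta^{7/4}).$$
Here $2q+S+\psi'\ge1/2$, so $|J/W|\lesssim\delta^{7/4}$.

{\it Step 5: The first derivatives.} Differentiate (\ref{epsi}) in $r$, recalling that $\Omega=1+Z-W$, and differentiate $\zeta$ in $\tau$. By (\ref{d1}) and the last bound in (\ref{r3}),
\begin{align*}
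\psi_r'&=-\tfrac32(1-w)W\psi_r+O\left(|w_r|+\kappa/L^2\right),\\
\zeta'&=-\tfrac32W\psi_r+O\left(\kappa/L^2\right).
\end{align*}
By (\ref{thermo}), (\ref{ec}) and $c\ge\sqrt w$,
$$|w_r|=\frac{w'}{\vartheta c}|\phi_r|\lesssim(\sqrt w)'\,|\phi_r|$$
on fluid lines, and $w_r=0$ on vacuum lines. By (\ref{zeta})-(\ref{z2}), $|\phi_r|\lesssim|\zeta|+\kappa/L$. Now put $V=|\psi_r|+(1-\sigma)|\zeta|$. Since $w<\sigma$, the damping in the first equation dominates the term $W\psi_r$ in the second, and so, almost everywhere,
$$V'\le C(\sqrt w)'\left(V+\kappa/L\right)+C\kappa/L^2.$$
We have $V(0)\le\Lambda L$, $\int(\sqrt w)'d\tau\le1$, and $\int_0^\tau\kappa\,d\tau\lesssim\kappa$. Gronwall's inequality gives $V\lesssim\kappa/L$, which is the last bound in (\ref{i2}). This proves Lemma \ref{improve}, and with it Theorem \ref{global}. $\Box$

\section{The Structure of the Singularity}\label{s6}

In this section we deduce Theorem \ref{main} from Theorem \ref{global}. Constants may now depend on $L$.
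\vspace{.2cm}

\noindent{\bf Proof of Theorem \ref{main}:} Theorem \ref{global} and Lemma \ref{conv} give a smooth solution of the Einstein equations on $r\le1$, $\tau\ge0$. Near $r=1$ it is a vacuum solution of mass $M$, and the flow lines $r=1$ are radial geodesics that fall from $\rb=1>2M$ to $\rb=0$. By Birkhoff's theorem, we can smoothly attach the part of the Kruskal spacetime that lies outside these geodesics and to the future of the initial surface. This gives the spacetime in (i). We extend $\tau$ continuously by setting $\tau=-\log\rb$ outside.

By (\ref{i1}), we can choose $\tau_0$ so that $e^{-\tau_0}<2M$, and $|\beta|\le1/2$ for $\tau\ge\tau_0$. A future causal vector in $r\le1$ is a positive multiple of $\bu+\xi\bee$ plus an angular vector, with $|\xi|\le1$. By (\ref{ue}), for $\tau\ge\tau_0$ it satisfies $d\tau>0$ and $|dr/d\tau|\le2E$. Outside the star, $\tau$ also increases along future causal curves when $\tau\ge\tau_0$, because $\rb<2M$ there. So no future causal curve leaves the region $\tau\ge\tau_0$, and (iii) follows from (\ref{r2}).

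Next we show that the initial surface is a Cauchy surface. Since $\bee h=-ah$, the one-form $-hu_idx^i$ is closed, so it is the differential of a time function on $r\le1$. Extend this function continuously to the outside as an increasing function of Kruskal time. The spacetime then has a continuous time function, and so it is strongly causal. Thus an inextendible causal curve that does not end on the initial surface eventually leaves every compact set for good, \cite{he}. Along a past directed causal curve, $\tau$ is bounded above, by the preceding paragraph. The Kruskal advanced time is then bounded above on the parts of the curve outside the star. So the curve lies in a compact set, and it must reach the initial surface.

The Weyl and Ricci parts of the curvature give
$$R_{ijkl}R^{ijkl}=H^4\left\{12W^2+3\Omega^2(5+6w+9w^2)\right\}.$$
We have $W+\Omega=1+Z\ge1/2$, and $H\ge e^\tau/\Lambda$ by (\ref{eH}). Outside the star the same scalar equals $48M^2e^{6\tau}$. So it tends to infinity uniformly as $\tau\to\infty$. If $\tau$ does not tend to infinity along a future inextendible causal geodesic, then $\tau$ is bounded above on it. Such a geodesic eventually stays in the Schwarzschild region with $\rb$ bounded below, and so it is complete. A future $C^2$ extension would contain a timelike geodesic that leaves our spacetime in finite proper time with bounded curvature, so there is no such extension. The remaining proper time $t=\int_\tau^\infty d\tau/H$ is finite, and $n\ge n_0e^\tau$. This proves (ii).

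Now fix a fluid shell $r>0$. Since $\psi\le\log(2/r^2)$, (\ref{r1}) shows that $\Omega$ is integrable in $\tau$. So is $\sigma-w$, by the argument of Lemma \ref{rates}. Hence, up to integrable errors,
$$\frac{H'}H=\frac32,\qquad\frac{(HE)'}{HE}=1-S=-\frac12,\qquad\frac{\rho'}\rho=\frac32(1+\sigma).$$
It follows that $te^{3\tau/2}$ has a positive limit, and the first statement in (iv) follows.

Finally, by (iii), the causal past of the center lies in $r\le Ce^{-(1+3\sigma)\tau/2}$ for large $\tau$. There (\ref{r2}) gives
$$W\le Cr^2e^{3(1-\sigma)\tau/2}\le Ce^{-(9\sigma-1)\tau/2}\to0.$$
By (\ref{B2}), $S$, $Z$ and $b$ tend to zero as well, and $\Omega\to1$. Also $w\to\sigma$ uniformly in the core, because $\sigma-w$ is decreasing and has a uniformly bounded integral. At $r=0$ we conclude that $H'/H\to\frac32(1+\sigma)$. Hence $Ht\to\frac2{3(1+\sigma)}$, and $\rho=3\Omega H^2/8\pi$ has the stated behavior. $\Box$

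\section{A Big Bang of Finite Mass}\label{s7}

Our solutions contain no shock waves, so no entropy condition restricts the direction of time. In the reversed solution $\tau$ decreases from $\infty$ to $0$, and $H$ is the local Hubble constant.

\begin{Theorem}\label{bang}
Fix an equation of state (\ref{eos}), (\ref{range}), with any value of $\varepsilon$, and let $\eta>0$. There is a smooth solution of finite total mass, Schwarzschild outside the fluid, which begins at a spacelike singularity inside a White Hole and extends to a Cauchy surface on which $2m/\rb<\eta$. It contains a comoving ball, carrying at least the fraction $1-\eta$ of the mass on that surface, and an epoch $0\le\tau\le\tau_1$, with these properties:

{\bf (i)} Throughout the epoch, $|S|$, $|W|$, $|b|$, $|\beta|$ and $|\Omega-1|$ are less than $\eta$ in the ball, and $\log\rho$ varies by less than $\eta$ across it at each $\tau$.

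{\bf (ii)} At the start $\tau=\tau_1$ of the epoch, $\rho>1/\eta$ and $p/\rho>\sigma-\eta$ in the ball, and its radius exceeds $1/\eta$ Hubble lengths.
\end{Theorem}

\noindent{\bf Proof:} We may assume $\eta<1$. Take the data of Theorem \ref{example}, with $r_1^3>1-\eta$ and $2M<\eta r_1^3$. Apply Theorem \ref{main}, reverse time, and rescale lengths to obtain the given value of $\varepsilon$. The ball is $r\le r_1$, and $\tau_1=2L$. The claims about $m$ follow from (\ref{Hb}).

In the ball, for $\tau\le2L$, (\ref{r2}) gives $\Theta\lesssim e^{-7L}$, while $\kappa\le L^2e^{3L}$. So (\ref{B2}), (\ref{i1}), (\ref{zeta}) and (\ref{z1}) show that all the quantities in (i) tend to zero as $L\to\infty$. At $\tau=2L$, the scale invariant quantity $z$ tends to infinity by (\ref{zlow}), and $\sigma-w\lesssim1/L$ by Lemma \ref{rates}. Lastly, $(\rb H)'=Q\,\rb H$ with $Q\ge\frac12-C\delta$, so $\rb H\gtrsim r_1e^L$ on the boundary of the ball. $\Box$
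\vspace{.2cm}

For $\alpha=\sigma=1/3$, this is a finite explosion of the kind proposed in \cite{st}. It passes through a radiation era and then a matter era, it leaves the White Hole, and it solves the Einstein equations exactly with one equation of state. The wave at its leading edge is a smooth layer across which $W$ rises to $1$.

\section{Concluding Remarks}

We have shown that the global structure of the OS solution occurs for fluids with physical equations of state, and that it occurs on an open set of spherically symmetric data. The pressure enters through its weight, which speeds up the collapse of the core relative to the growth of the shear. Its gradient remains negligible, because the Hubble length shrinks faster than the lengths on which the solution varies.

Several restrictions should be kept in mind. The open set consists of massive stars with very uniform cores, and we make no claim about generic data. The condition $W>0$ excludes an exactly uniform core, so the Big Bang of Theorem \ref{bang} is isotropic in the limit $\tau\to\infty$ only at the center. We follow that explosion only for a finite time after it leaves the White Hole. The sound speed is smooth across the surface of the star, so the surface falls freely, as it does in the OS solution, and we do not treat a surface accelerated by the pressure. Section \ref{s3} suggests that the threshold $\sigma=1/9$ is sharp for this type of collapse, but we have not proved this. Finally, all our perturbations are spherically symmetric. Without symmetry, a singularity of Schwarzschild type is expected to become oscillatory, and Theorem \ref{main}(iv) should not be expected to persist.

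\end{document}
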